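\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Main}{Theorem}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem*{Example}{Example}
\newtheorem*{Remark}{Remark}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\Q}{\mathbf{Q}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Supp}{Supp}

\title{A linear criterion for $k$-very ampleness in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

A line bundle $D$ on a smooth complex projective variety $X$ {\sf separates} a finite subscheme $\xi$ if the restriction $H^0(X,D)\to H^0(\xi,D_{|\xi})$ is onto. It is {\sf $k$-very ample} if it separates every subscheme of length at most $k+1$. For $k=0$ this is global generation and for $k=1$ it is very ampleness.

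On a curve, $K_X+L$ is $k$-very ample as soon as $\deg L\geq k+2$. On a surface, the theorem of Reider \cite{Re}, as extended by Beltrametti and Sommese \cite{BS}, gives the same conclusion when $L^2\geq 4k+5$ and $L\cdot C\geq 2k+2$ for all curves $C$. Both criteria are numerical, uniform in $X$ and linear in $k$. The problem is to find a criterion with these three properties in higher dimension. For threefolds, Bayer, Bertram, Macr\`\i{} and Toda \cite{BBMT} derived one from a conjectural Bogomolov--Gieseker inequality, but that inequality fails in general \cite{Sc}.

We solve the problem in every dimension for $2K_X+L$, and for $K_X+L$ when $L-K_X$ is nef. Only the degrees of curves are needed.

\begin{Main}\label{main}
Let $X$ be a smooth complex projective variety of dimension $n\geq2$, let $k\geq 0$, and let $L$ be an ample line bundle such that
$$L\cdot C\geq (n+1)^{5n}(k+1)\qquad\text{for every curve } C\subset X .$$
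Then
\begin{itemize}
\item[i)] $2K_X+L$ is $k$-very ample;
\item[ii)] $K_X+L$ is $k$-very ample if $L-K_X$ is nef;
\item[iii)] $L$ is $k$-very ample if $L-2K_X$ is nef.
\end{itemize}
\end{Main}

Parts ii) and iii) apply to every polarization of a manifold with $-K_X$ nef, hence to Fano, Calabi--Yau, hyperk\"ahler and abelian varieties. On these the largest $k$ for which a very ample $L$ is $k$-very ample equals the least degree of a curve, up to a factor depending only on $n$ (Corollary \ref{two}). In particular the linear dependence on $k$ is optimal.

When $K_X$ is large compared with $L$, the method gives a bound for the multiples of $L$ which is sublinear in the size of $K_X$. Put
$$\theta_n=\max_{1\leq q\leq n-1}\ \frac{q}{n-q}\sum_{i=q+1}^{n-1}\frac1i .$$
Thus $\theta_2=0$, $\theta_3=1/4$, $\theta_4=1/3$, $\theta_5=7/18$, and always $\theta_n<1$.

\begin{Main}\label{mult}
Let $X$ be a smooth complex projective variety of dimension $n\geq 2$, let $L$ be ample, and let $\tau\geq1$ be such that $\tau L-K_X$ is nef. Then $K_X+mL$ is $k$-very ample for every integer
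$$m\geq (2n+2)^{2n}\,(k+1)\,\tau^{\theta_n}.$$
\end{Main}

We do not prove ii) without a hypothesis on $K_X$. For $k=1$ that would give Fujita's very ampleness conjecture up to the value of the constant, which is open already for threefolds. Our constants are also far larger than those predicted in \cite{BBMT}.

The closest earlier work is Demailly's numerical criterion \cite{De1}, together with the algebraic approach to it by Ein, Lazarsfeld and Nakamaye \cite{ELN}. Its main statements concern jets at finitely many points and involve a nef twist of the tangent bundle. Demailly deduced effective very ampleness of $2K_X+mL$; the bounds were improved by Siu \cite{Si} and in \cite{De2}, and they lead to bounds for $K_X+mL$ that are linear in $\tau$. Separation of distinct points was treated by Angehrn and Siu \cite{AS}, and in terms of degrees of curves by Chen, Church and Zhao \cite{CCZ}. Statements on jets or on distinct points do not give a linear criterion for all subschemes. A curvilinear scheme of length $k+1$ needs jets of order $k$, and these impose about $k^n/n!$ conditions.

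The central idea of our proof is Demailly's: a condition at finitely many points costs a bounded amount of self-intersection, and this bounds the degrees of the base loci that it creates. Proposition \ref{degree} is a variant of his self-intersection inequality, and Theorem \ref{mult} comes from optimizing a recursion of the same shape as his. We replace the regularization of currents by the global generation of multiplier ideals, which goes back to Siu, and by subadditivity \cite{DEL}; thus the canonical class takes the place of the tangent bundle. Skoda's theorem and Lech's inequality then make the cost of an arbitrary subscheme proportional to its length.

\section{Preliminary results}

We work over the complex numbers and follow the notation of \cite{La}. Subvarieties and curves are closed, reduced and irreducible. Line bundles are written additively, and a divisor and its pull back to a birational model have the same name. For $H$ ample we set $\deg_HV=H^{\dim V}\cdot V$. Samuel multiplicities are denoted by $e(\,\cdot\,)$. Throughout, $X$ is smooth and projective of dimension $n\geq2$.

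\begin{Definition}
Let $\fa\subset\OO_X$ be a nonzero ideal and $\mu:Y\to X$ a log resolution, with $\fa\OO_Y=\OO_Y(-F)$. For rational $c\geq0$ the {\sf multiplier ideal} is
$$\JJ(\fa^c)=\mu_*\OO_Y(K_{Y/X}-\lfloor cF\rfloor).$$
It decreases as $c$ grows, and $\fa\subset\JJ(\fa)$.
\end{Definition}

\begin{Theorem}[{\cite[Chapter 9]{La}, \cite{DEL}}]\label{facts}
Let $\fa\subset\OO_X$ be a nonzero ideal.
\begin{itemize}
\item[i)] (Nadel vanishing) If $M$ and $D$ are line bundles, $\fa\otimes M$ is globally generated and $D-cM$ is ample, then $H^i(X,\JJ(\fa^c)\otimes(K_X+D))=0$ for $i>0$.
\item[ii)] (Skoda) $\JJ(\fa^n)\subset\fa$.
\item[iii)] (Subadditivity) $\JJ(\fa^{jc})\subset\JJ(\fa^c)^j$ for every integer $j\geq1$.
\item[iv)] If $\JJ(\fa^c)$ vanishes on a subvariety $V$, then $c\cdot\ord_V\fa\geq1$.
\end{itemize}
\end{Theorem}

\begin{Theorem}[Lech \cite{Le}]\label{lech}
If $I$ is an ideal of finite colength in a regular local ring $R$ of dimension $n$, then $e(I)\leq n!\,\mathrm{length}(R/I)$.
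\end{Theorem}

\begin{Theorem}[Fujita approximation, {\cite[11.4.11]{La}}]\label{fujita}
Let $D$ be a big divisor on a smooth projective $n$-fold, and let $M_r$ be the free part of $|rD|$ on a resolution of its base ideal. Then $\vol(D)=\limsup_r M_r^n/r^n$.
\end{Theorem}

\begin{Theorem}\label{free}
Let $L$ be ample and put $m_0=(n^2+n+2)/2$.
\begin{itemize}
\item[i)] (Mori \cite{Mo}) If $c>0$ and $cL\cdot C\geq n+1$ for all curves $C$, then $K_X+cL$ is nef.
\item[ii)] (Angehrn--Siu \cite{AS}) $K_X+m_0L$ is globally generated.
\end{itemize}
\end{Theorem}

Since $m_0\geq n+2$, the bundle in ii) is also ample.

We shall often use the following rule. An intersection number of nef classes does not decrease if one factor $Q$ is replaced by a class $Q'$ with $Q'-Q$ effective.

\section{Proof of Theorem 1}

The plan is as follows. Given $\xi$, we construct a linear system whose multiplier ideal lies in the ideal of $\xi$, and whose free part has lost a self-intersection proportional to the length of $\xi$. If the points of $\xi$ are isolated zeros of the multiplier ideal, then vanishing separates $\xi$. Otherwise a component of positive dimension meets $\xi$, and its degree is bounded by the self-intersection that was lost.

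We set things up so that they serve for Theorem \ref{mult} too. Fix an ample $L$, a number $\tau\geq1$ with $\tau L-K_X$ nef, an integer $m\geq1$, and a subscheme $\xi$ of length $\ell\geq1$ with ideal $I$. Put
$$H=mL,\qquad A=K_X+m_0L,\qquad \sigma=(n+1)^{2n}\ell,\qquad b=\frac{1+nm_0+(n+1)\tau}{m}.$$
Since $n+3+nm_0\leq (n+1)^3/2$ for $n\geq2$, we have
\begin{equation}\label{b}
1+mb\leq \tfrac12(n+1)^3\tau .
\end{equation}
Up to Proposition \ref{degree} included, we assume that $H^n\geq\sigma$.

\begin{Lemma}\label{system}
There are an integer $r\geq1$ and a nonzero ideal $\fb\subset\OO_X$ with the following properties.
\begin{itemize}
\item[i)] $\fb\otimes rH$ is globally generated.
\item[ii)] $\JJ(\fb^{\,c/r})\subset I$, where $c=n/(n+1)$.
\item[iii)] Write $\fb\OO_Y=\OO_Y(-rN)$ on a log resolution $Y$. Then the nef $\Q$-divisor $P=H-N$ satisfies $H^n-P^n<\sigma$.
\end{itemize}
\end{Lemma}

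\begin{proof}
Let $X'\to X$ be a log resolution of $I$, with $I\OO_{X'}=\OO_{X'}(-E)$, and let $D=H-(n+1)E$. Then
$$H^0(X,I^{(n+1)r}\otimes rH)\subset H^0(X',rD)\subset H^0(X,rH).$$
Let $e(I)$ be the sum of the multiplicities of $I$ at the points of $\xi$. The colength of $I^{(n+1)r}$ is $(n+1)^ne(I)r^n/n!+O(r^{n-1})$, and $e(I)\leq n!\,\ell$ by Theorem \ref{lech}. Hence
$$\vol(D)\geq H^n-(n+1)^nn!\,\ell>H^n-\sigma\geq0 .$$
By Theorem \ref{fujita} there is an $r$ such that $|rD|\neq\emptyset$ and its free part $M_r$ has $M_r^n>r^n(H^n-\sigma)$. Let $\fb$ be the base ideal on $X$ of the subspace $H^0(X',rD)\subset H^0(X,rH)$. Then i) is clear, and iii) holds because $rP=M_r$ on a common resolution. On that resolution $N\geq(n+1)E$. Therefore $\JJ(\fb^{\,c/r})\subset\JJ(I^n)\subset I$ by Skoda's theorem.
\end{proof}

Fix such $r$ and $\fb$. For an integer $t\geq1$ let
$$\JJ_t=\JJ(\fb^{\,t/r}),$$
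and let $Z_t\subset X$ be the zero set of $\JJ_t$. These are proper closed subsets, and $\Supp\xi\subset Z_1\subset Z_2\subset\cdots$.

\begin{Lemma}\label{lift}
Let $\xi'$ be the union of the connected components of $\xi$ supported at non-isolated points of $Z_1$. If $\xi'$ is empty or is separated by $K_X+H$, then $\xi$ is separated by $K_X+H$.
\end{Lemma}

\begin{proof}
Let $W$ be the subscheme defined by $\JJ(\fb^{\,c/r})$, with $c=n/(n+1)$. Then $\xi\subset W$ and $\Supp W\subset Z_1$. As $(1-c)H$ is ample, Nadel vanishing shows that
$$H^0(X,K_X+H)\longrightarrow H^0(W,(K_X+H)_{|W})$$
is onto. Write $\xi=\xi'\sqcup\xi''$. Each point of $\xi''$ supports a finite connected component of $W$. So there is a global section with any prescribed restriction to $\xi''$ which vanishes on the remaining components of $W$, and in particular on $\xi'$. The assertion follows.
\end{proof}

The next lemma is the point where the canonical class enters.

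\begin{Lemma}\label{generated}
Let $B_t=K_X+tH+L+nA$.
\begin{itemize}
\item[i)] $\JJ_t\otimes B_t$ is globally generated, and $(t+b)H-B_t$ is nef.
\item[ii)] If $\JJ_t\OO_Y=\OO_Y(-G)$ on a common log resolution $Y$ of $\fb$ and $\JJ_t$, then $G\leq tN$.
\end{itemize}
\end{Lemma}

\begin{proof}
For $1\leq i\leq n$ the divisor $L+(n-i)A$ is ample, so Nadel vanishing gives $H^i(X,\JJ_t\otimes(B_t-iA))=0$. Thus $\JJ_t\otimes B_t$ is $0$-regular with respect to the ample and globally generated bundle $A$. By Mumford's theorem \cite[1.8.5]{La} it is globally generated. The definition of $b$ gives
$$(t+b)H-B_t=(n+1)(\tau L-K_X),$$
which is nef. Finally, $\fb^t\subset\JJ(\fb^t)\subset\JJ_t^{\,r}$ by subadditivity, and so $trN\geq rG$.
\end{proof}

We can now bound the degree of a subvariety of $Z_t$.

\begin{Proposition}\label{degree}
Let $V\subset Z_t$ be a subvariety of codimension $p$ in $X$, with $1\leq p\leq n-1$. Let $t_1\geq\dots\geq t_{p-1}$ be positive multiples of $t$. Assume that, for each $i$, every component of $Z_{t_i}$ containing $V$ has codimension greater than $i$. Then
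$$\deg_HV<\sigma\,t^p\prod_{i=1}^{p-1}\Bigl(1+\frac b{t_i}\Bigr).$$
\end{Proposition}

\begin{proof}
Let $\mu:Y\to X$ be a common log resolution of $\fb$ and the $\JJ_{t_i}$, with $\JJ_{t_i}\OO_Y=\OO_Y(-G_i)$. Let $D_i$ be the divisor of a general section of $\JJ_{t_i}\otimes B_{t_i}$. By Lemma \ref{generated} we have $\mu^*D_i=G_i+M_i$, where $M_i$ is a general member of a free linear system. We estimate from both sides the number
$$\delta=N\cdot M_1\cdots M_{p-1}\cdot H^{n-p}.$$
For $p=1$ the products over $i$ are empty, and the intersections $T$ and $\widetilde T$ below are $X$ and $Y$.

\medskip\noindent{\sc Claim 1.} $\delta<\sigma\prod_i(t_i+b)$.

\medskip
Put $Q_i=(t_i+b)H-G_i$. By Lemma \ref{generated} i), $Q_i-M_i$ is nef, and so is $Q_i$. Since $N=H-P$ is effective,
$$\delta\leq N\cdot\prod_iQ_i\cdot H^{n-p}=\prod_iQ_i\cdot H^{n-p+1}-P\cdot\prod_iQ_i\cdot H^{n-p}.$$
The first term on the right is at most $\prod_i(t_i+b)\,H^n$, because the $G_i$ are effective. For the second term, note that $Q_i-(t_iP+bH)=t_iN-G_i$ is effective by Lemma \ref{generated} ii). Moreover $P^j\cdot H^{n-j}\geq P^n$ for all $j$, because $H-P$ is effective. Hence
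$$P\cdot\prod_iQ_i\cdot H^{n-p}\geq P\cdot\prod_i(t_iP+bH)\cdot H^{n-p}\geq\prod_i(t_i+b)\,P^n .$$
Claim 1 now follows from Lemma \ref{system} iii).

\medskip\noindent{\sc Claim 2.} $\delta\geq t^{-p}\bigl(\prod_it_i\bigr)\deg_HV$.

\medskip
By subadditivity $\JJ_{t_i}\subset\JJ_t^{\,t_i/t}$, so $\ord_VD_i\geq t_i/t$. In particular the scheme $T=D_1\cap\dots\cap D_{p-1}$ contains $V$.

Suppose $p\geq2$. We check that no component of $T$ containing $V$ lies in $Z_{t_1}$. Work in $\mathrm{Spec}\,\OO_{X,V}$, which has dimension $p$, and put $S_i=Z_{t_1}\cap D_2\cap\dots\cap D_i$. We show by induction that $S_i$ has codimension greater than $i$. For $i=1$ this is assumed. For $i>1$, a component of $S_{i-1}$ of codimension exactly $i$ is not contained in $Z_{t_i}$, by hypothesis. So it is not contained in the general divisor $D_i$, which completes the induction. Thus $T\cap Z_{t_1}\subset S_{p-1}$ is the closed point, while all components of $T$ have positive dimension.

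On $U=X\setminus Z_{t_1}$ the $D_i$ are general members of free systems, because $Z_{t_i}\subset Z_{t_1}$. So they meet properly there. It follows that $\OO_{T,V}$ is a complete intersection of dimension one, and its multiplicity satisfies
\begin{equation}\label{eT}
e(\OO_{T,V})\geq\prod_i\ord_VD_i\geq\prod_i\frac{t_i}{t}.
\end{equation}
For $p=1$ the same holds trivially, with $U=X$.

Let $\widetilde T=M_1\cap\dots\cap M_{p-1}$. It has pure codimension $p-1$, and none of its components lies in $\Supp N$. Hence $\mu_*(N\cdot\widetilde T)$ is an effective $\Q$-cycle of dimension $n-p$, whose $H$-degree is $\delta$. Over $U$ we have $M_i=\mu^*D_i$, so $\mu_*[\widetilde T]=[T]$ on $U$. Every component of $T$ containing $V$ meets $U$. It therefore appears in $\mu_*[\widetilde T]$ with its multiplicity in $T$, and it is not contained in the zero set of $\fb$. By the birational invariance of Segre classes \cite[4.2, 4.3]{Fu}, the coefficient of $V$ in $\mu_*(rN\cdot\widetilde T)$ is at least
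$$e(\fb\OO_{T,V})\geq\ord_V\fb\cdot e(\OO_{T,V}).$$
Now $\ord_V\fb\geq r/t$ by Theorem \ref{facts} iv). Together with (\ref{eT}) this proves Claim 2, and the two claims give the proposition.
\end{proof}

From this we obtain a statement of Reider type: a subscheme can fail to be separated only along curves of small degree.

\begin{Theorem}\label{reider}
Let $L$ be ample and $\tau L-K_X$ nef, with $\tau\geq1$. Let $\xi$ be a subscheme of length $\ell$ which is not separated by $K_X+L$. Then there is a nonempty $\xi'\subset\xi$, not separated by $K_X+L$, such that each point of $\xi'$ lies on a curve $C$ with
$$L\cdot C<2^{1-n}(n+1)^{5n-3}\,\tau^{n-1}\,\ell .$$
\end{Theorem}

\begin{proof}
Take $m=1$ and put $\beta=\frac12(n+1)^3\tau$. By (\ref{b}) we have $m_0+\tau\leq 1+b\leq\beta$. The bound to be proved is $L\cdot C<\beta^{n-1}\sigma$.

We first find $\xi'$ such that each $x\in\xi'$ lies on a subvariety $V$ of some dimension $j\geq1$ with
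\begin{equation}\label{V}
\deg_LV<\beta^{n-j}\sigma .
\end{equation}
If $L^n<\sigma$, take $\xi'=\xi$ and $V=X$. Otherwise take $\xi'$ as in Lemma \ref{lift}; by that lemma it is nonempty and not separated. A point $x\in\xi'$ lies on a component $V$ of $Z_1$ of positive dimension. The only component of $Z_1$ containing $V$ is $V$ itself. So Proposition \ref{degree} applies with $t=t_1=\dots=t_{p-1}=1$, and it gives (\ref{V}).

Since $A$ is ample and globally generated, its sections vanishing at $x$ have finitely many common zeros. Hence $j-1$ general such sections cut on $V$ an effective $1$-cycle passing through $x$. Let $C$ be a component through $x$. The class $(m_0+\tau)L-A$ is nef, and therefore
$$L\cdot C\leq L\cdot A^{j-1}\cdot V\leq\beta^{j-1}\deg_LV<\beta^{n-1}\sigma .\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
In the three cases put, respectively,
$$L'=K_X+L,\qquad L'=L,\qquad L'=L-K_X .$$
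We must show that $K_X+L'$ is $k$-very ample. In each case $L'-K_X$ is nef. The class $L'-\frac12L$ is nef as well. In case i) it is $K_X+\frac12L$, which is nef by Theorem \ref{free} i), since $L\cdot C\geq2n+2$ for all curves. In case ii) this is clear, and in case iii) the class is $\frac12(L-2K_X)$. In particular $L'$ is ample.

Suppose that $K_X+L'$ does not separate a subscheme of length at most $k+1$. Theorem \ref{reider}, applied to $L'$ with $\tau=1$, produces a curve $C$ with
$$L\cdot C\leq2L'\cdot C<2^{2-n}(n+1)^{5n-3}(k+1).$$
This contradicts the hypothesis.
\end{proof}

The criterion is necessary as well as sufficient, up to the constant.

\begin{Corollary}\label{two}
Let $L$ be very ample with $L-2K_X$ nef. Let $k(L)$ be the largest $k$ such that $L$ is $k$-very ample, and let $d(L)$ be the least $L$-degree of a curve. Then
$$k(L)\leq d(L)<(n+1)^{5n}\,(k(L)+2).$$
\end{Corollary}

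\begin{proof}
Any $k(L)+1$ points of a curve $C$ are separated by $L$. Hence $k(L)+1\leq h^0(C,L_{|C})\leq L\cdot C+1$. The second inequality follows from Theorem \ref{main} iii), since $L$ is not $(k(L)+1)$-very ample.
\end{proof}

\begin{Example}
Let $X$ be an abelian variety whose N\'eron--Severi group is generated by a polarization $L$ of type $(1,\dots,1,d)$. The class of a curve is an integral multiple of the primitive class $L^{n-1}/(n-1)!$, so its degree is at least $nd$. By Theorem \ref{main}, $L$ separates all subschemes of length at most $nd/(n+1)^{5n}$. This is a fixed proportion of $h^0(X,L)=d$. On the other hand, $L$ can generate $s$-jets at a point only if $\binom{n+s}{n}\leq d$. So arguments that pass through jets cannot go beyond length $O(d^{1/n})$.
\end{Example}

\section{Proof of Theorem 2}

We now use Proposition \ref{degree} with different values of the $t_i$, and remove the components of the sets $Z_t$ one codimension at a time. Write $\theta=\theta_n$. The choice of the $t_i$ rests on the following computation.

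\begin{Lemma}\label{exponents}
There are real numbers $0\leq y_1\leq\dots\leq y_{n-1}\leq1-\theta$ such that
$$p\,y_p-\sum_{i<p}y_i\geq p-n\theta\qquad\text{for }1\leq p\leq n-1 .$$
\end{Lemma}

\begin{proof}
The $q$-th term in the definition of $\theta$ is at most $\frac q{q+1}\cdot\frac{n-1-q}{n-q}$, so $n\theta<n-1$. Now let $q$ be the least integer greater than $n\theta$; then $1\leq q\leq n-1$. Set
$$y_p=0\quad(p<q),\qquad y_p=1-\frac{n\theta}q+\sum_{i=q+1}^p\frac1i\quad(p\geq q).$$
This sequence is nonnegative and nondecreasing. By the definition of $\theta$,
$$y_{n-1}\leq1-\frac{n\theta}q+\frac{(n-q)\theta}q=1-\theta .$$
For $p<q$ the required inequality reads $0\geq p-n\theta$, which is true. For $p=q$ it is an equality. For $p>q$, passing from $p-1$ to $p$ increases the left side by $p(y_p-y_{p-1})=1$, so equality persists.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mult}]
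Let $\xi$ have length $\ell\leq k+1$, and use the notation of Section 2. The hypothesis on $m$ gives
$$m\geq4^n\sigma\,\tau^\theta .$$
In particular $H^n\geq\sigma$, and $b\leq\tau^{1-\theta}$ by (\ref{b}). For $1\leq p\leq n-1$ let $t_p$ be the power of $2$ with
$$\tau^{1-\theta-y_p}\leq t_p<2\,\tau^{1-\theta-y_p}.$$
These are positive integers, $t_p$ divides $t_i$ for $i\leq p$, and $1+b/t_i\leq2\tau^{y_i}$.

We prove by induction on $p\leq n-1$ that all components of $Z_{t_p}$ have codimension greater than $p$. They have codimension at least $p$. For $p=1$ this holds because $Z_{t_1}\neq X$, and for $p>1$ because $Z_{t_p}\subset Z_{t_{p-1}}$. Suppose that a component $V$ has codimension exactly $p$. By the inductive hypothesis, Proposition \ref{degree} applies with $t=t_p$. Together with Lemma \ref{exponents} it gives
$$\deg_HV<2^{2p-1}\sigma\,\tau^{\,p(1-\theta-y_p)+\sum_{i<p}y_i}\leq4^n\sigma\,\tau^{(n-p)\theta}\leq m^{n-p}.$$
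This is impossible, since $\deg_HV=m^{n-p}\deg_LV\geq m^{n-p}$.

Taking $p=n-1$, we find that $Z_1\subset Z_{t_{n-1}}$ is finite. By Lemma \ref{lift}, $K_X+mL$ separates $\xi$.
\end{proof}

\begin{Remark}
The vanishing used in Lemma \ref{lift} persists after adding a nef line bundle. Hence the bundles in Theorems \ref{main} and \ref{mult} remain $k$-very ample after any nef twist.
\end{Remark}

\end{document}
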